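# No contact and global solutions for a three-dimensional viscous fluid under a plate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional incompressible Navier–Stokes equations in the moving domain between a rigid floor and a plate. For a plate with Kelvin–Voigt damping and initial shape in $H^3$, we prove that no weak solution touches the floor, whatever the size of the data. The exponent $3$ is sharp. We also construct global weak solutions for all finite-energy data, with or without damping. With square-root damping, their contact times form a closed null set. In the unforced periodic problem, we prove exponential convergence to equilibrium from arbitrarily large data for both kinds of damping.

## 1. Introduction

We consider two geometries:

- **(P)** the periodic plate, $\omega=\mathbb T^2$;
- **(C)** the clamped plate, where $\omega\subset\mathbb R^2$ is a bounded Lipschitz domain and $h=1$, $\nabla h=0$ on $\partial\omega$.

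The fluid fills $\Omega_h=\{(x,z):x\in\omega,\ 0<z<h(t,x)\}$ and has velocity $u=(v,u_3)$. The operators $\nabla,\Delta,\operatorname{div}$ act on $x$. We write $D=(\nabla,\partial_z)$ and $\mathbf n=(-\nabla h,1)$. The system is

$$
\begin{aligned}
&u_t+(u\cdot D)u-(\Delta+\partial_z^2)u+Dp=f,\qquad D\cdot u=0\quad\text{in }\Omega_h,\\
&u=h_te_3\ \text{ on }z=h,\qquad u=0\ \text{ on the rigid walls},\\
&h_{tt}+\Delta^2h-\gamma\Delta h_t+\kappa\Delta^2h_t=g+(p-\mathbf n\cdot Du_3)|_{z=h}.
\end{aligned}\tag{1}
$$

Here $\kappa\ge0$ is the Kelvin–Voigt damping and $\gamma\ge 0$ is the square-root damping. With $\|\cdot\|$ the $L^2$ norm on $\omega$ or $\Omega_h$, the energy and dissipation are

$$
E=\tfrac12\big(\|u\|^2+\|h_t\|^2+\|\Delta h\|^2\big),\qquad
\mathcal D=\|Du\|^2+\gamma\|\nabla h_t\|^2+\kappa\|\Delta h_t\|^2 .
$$

### Previous results

Chueshov and Ryzhkova [9] obtained global well-posedness, exponential stability of the linear problem, and a global attractor, for a model in which the fluid equations are linearized and the domain is frozen. For the full system (1), the first obstacle to a global theory is that the plate might touch the floor.

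Chambolle, Desjardins, Esteban and Grandmont [8] constructed weak solutions for $\kappa>0$, and Grandmont [11] did so without damping. Both constructions stop at the first contact.

In two dimensions, Grandmont and Hillairet [12] excluded contact for a damped beam, and Liu [14] recently removed the damping. Casanova, Grandmont and Hillairet [7] had earlier constructed global weak solutions that allow contact. For compressible fluids, see Trifunović [15].

In three dimensions, the best results known to us are due to Bukal, Kukavica, Li and Muha, in case (P) with $\kappa=0$. They proved:

- absence of contact, *assuming* that $u\in H^1_tL^2$ and $h\in L^\infty_tH^{10/3}\cap H^1_tH^1$ [4];
- global existence when the energy is *small* relative to the square of the mean height [5];
- exponential decay of smooth solutions with *small* data, for $\gamma>0$ [6].

### New results

Throughout, the initial data have finite energy and $\min h_0>0$. The forces satisfy $f\in L^2_{\rm loc}([0,\infty);L^2)$ and $g\in L^2_{\rm loc}([0,\infty);H^{-1})$, with $L^2$ in place of $H^{-1}$ if $\gamma=\kappa=0$.

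Weak solutions are defined in Section 2. We call one *dissipative* if

$$
E(t)+\int_s^t\mathcal D\le E(s)+\int_s^t\Big(\int_{\Omega_h}f\cdot u+\langle g,h_t\rangle\Big)\quad\text{for a.e. }t>s\tag{2}
$$

holds for $s=0$ and for almost every $s>0$. The theorems cover both geometries unless stated otherwise.

**Theorem 1 (no contact).** *Let $\kappa>0$ and $h_0\in H^3_{\rm loc}(\omega)$.*

*(a) Every weak solution on $[0,T]$ satisfies $h\in L^\infty(0,T;H^3_{\rm loc})$ and $h\ge c>0$. The constant $c$ depends only on the data and on upper bounds for $T$ and $\operatorname{ess\,sup}E+\int_0^T\mathcal D$.*

*(b) There is a global dissipative weak solution.*

*(c) If $f=g=0$, every global dissipative solution satisfies $\inf_{t,x}h>0$ in case (P), and $\min_x h(t,x)\ge e^{-C(1+t)^3}$ in case (C).*

In particular, the solutions of [8] are global when $h_0\in H^3_{\rm loc}$. Part (a) also covers the von Kármán, Berger and Kirchhoff plates of [9]. Their nonlinear forces map bounded sets of $H^2$ to bounded sets of $H^{-1}$, so they can be included in $g$.

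**Theorem 2 (sharpness).** *Let $\kappa>0$ and $2\le s<3$. There are data with $h_0\in H^s$, $f\in L^\infty_tL^2$ and $g\in L^\infty_tH^{-1}$ for which a weak solution touches the floor in finite time.*

**Theorem 3 (global existence for all data).** *For all $\gamma,\kappa\ge0$, including $\gamma=\kappa=0$, there is a global weak solution satisfying (2) with $s=0$. If $\kappa=0<\gamma$, it also satisfies*

$$
\sup_{t\le T}\int_\omega\frac{dx}{h}+\int_0^T\Big(\|h\|_{H^3(\omega')}^2+\log_+\frac1{\min_x h}\Big)dt<\infty
$$

*for all $T<\infty$ and $\omega'\Subset\omega$. In that case its contact times form a closed set of measure zero.*

Let $h_*$ minimize $\|\Delta h\|$ subject to the boundary conditions and $\int h=\int h_0$. In case (P), it is the mean height.

**Theorem 4 (stabilization).** *Let $f=g=0$. The estimate*

$$
\|u\|^2+\|h_t\|^2+\|h-h_*\|_{H^2}^2\le Ce^{-\lambda t}\quad\text{for a.e. }t\tag{3}
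$$

*holds with some $\lambda>0$ in each of the following cases.*

*(a) Case (P), with data of any size: every global dissipative solution if $\kappa>0$ and $h_0\in H^3$, and the solution of Theorem 3 if $\kappa=0<\gamma$. The latter has no contact after a finite time.*

*(b) Any $\gamma,\kappa\ge0$: every global dissipative solution with $\liminf_{t\to\infty}\min_x h>0$.*

*(c) Any $\gamma,\kappa\ge0$: the solution of Theorem 3, provided $E(0)$ is less than the bending energy of every shape of the same volume that touches the floor.*

We do not prove uniqueness. We also leave open whether contact can occur for large data when $\kappa=0$.

### Method

We test the plate equation with $-\Delta h$ and the fluid equation with the corresponding Poiseuille field. This multiplier comes from [12] and, in three dimensions, from [4]. It is the analogue of the thin-film entropy of Bernis and Friedman [1].

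The new point is that the resulting estimate closes in the energy class, although the fluid domain need not even be Lipschitz. After suitable integrations by parts, every singular error term is controlled by the dissipation and by $|\nabla h|^2/h$. This quotient is no larger than $\nabla^2h$ in $L^2$ and $L^4$, up to a constant. We obtain bounds for $\int 1/h$ and $\kappa\|h\|_{H^3}^2$, and together they exclude contact by a logarithmic margin.

## 2. Weak solutions

In case (P), $H^k_0$ means $H^k$. A *profile* is a function $h\ge0$ with $h-1\in H^2_0(\omega)$. In case (C), we extend it by $1$ outside $\omega$.

Let $\mathcal H_h$ be the space of divergence-free $L^2_{\rm loc}$ fields on $\mathbb T^2\times\mathbb R$ or $\mathbb R^3$ that vanish outside $\omega\times(0,\infty)$ and have the form $b(x)e_3$ for $z>h$. Write $\tau u=b$ for this plate velocity, and set

$$
(u,w)_h=\int_{\Omega_h}u\cdot w+\int_\omega\tau u\,\tau w .
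$$

This formula also makes sense for fields attached to other profiles. Let $Q=\omega\times(0,H)$, where $H$ exceeds all heights under consideration by at least $1$. On $\mathcal H_h$, the norm $\|\cdot\|_h$ is equivalent to that of $L^2(Q)$.

Let $\mathcal V_h\subset\mathcal H_h$ consist of the fields with $v\in H^1$ and $u_3\in H^1(\{z<h\})$. Since $\partial_zu_3=-\operatorname{div}v$, these fields are continuous on almost every vertical line. This encodes the no-slip conditions. Poincaré's inequality on vertical lines gives

$$
\|u/h\|\le\|\partial_zu\|.\tag{4}
$$

For an $\mathbb R^2$-valued function $\Psi$, put $\operatorname{rot}\Psi=(\partial_z\Psi,-\operatorname{div}\Psi)$. Every $u\in\mathcal H_h$ equals $\operatorname{rot}\int_0^zv$. In particular,

$$
\tau u=-\operatorname{div}q,\qquad q=\int_0^hv\,dz,\tag{5}
$$

so $\tau u$ has mean zero.

Let $\mathcal T_h$ be the set of fields $\operatorname{rot}\int_0^z\varphi$ with $\varphi\in C_c^\infty(\Omega_h;\mathbb R^2)$. A *test field* is a time-dependent field of this form, with $\varphi$ smooth and compactly supported in $\{0\le t\le T,\ (x,z)\in\Omega_{h(t)}\}$. As in [7], test fields vanish near any contact.

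**Definition.** Let $u_0\in\mathcal H_{h_0}$. A *weak solution* on $[0,T]$ is a pair $(u,h)$ with the following properties.

- $h\in L^\infty_tH^2\cap W^{1,\infty}_tL^2$, each $h(t)$ is a profile, and $h(0)=h_0$.
- $u(t)\in\mathcal V_{h(t)}$ and $\tau u=h_t$ for almost every $t$, with $E\in L^\infty$ and $\mathcal D\in L^1$.
- For every test field $w$, with $b=\tau w$, and almost every $t$,

$$
\begin{aligned}
\big[(u,w)_h\big]_0^t&+\int_0^t\Big(\int_{\Omega_h}Du:Dw+\int_\omega\big(\Delta(h+\kappa h_t)\Delta b+\gamma\nabla h_t\cdot\nabla b\big)\Big)\\
&=\int_0^t\Big((u,w_t)_h+\int_{\Omega_h}\big((u\cdot D)w\cdot u+f\cdot w\big)+\langle g,b\rangle\Big),
\end{aligned}\tag{6}
$$

where $u(0)$ means $u_0$. A solution is *global* if it is a solution on every $[0,T]$.

The bounds on $h$ give it a uniform modulus of continuity in $(t,x)$. By (5), the volume $\int h$ is conserved.

### Test fields that follow the plate

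Suppose $\min h>0$. The Gauss formula

$$
\int_{\Omega_h}D\cdot F=\int_\omega F(x,h)\cdot\mathbf n
$$

holds for $F\in W^{1,\ell}(\Omega_h)$, $\ell>1$, vanishing on the rigid walls. To see this, substitute $z=yh(x)$ and use that $\nabla h$ lies in every $L^k$ with $k<\infty$. In particular, $u\in\mathcal V_h$ belongs to $H^1(Q)$ if $\tau u\in H^1$.

Put $\chi(y)=3y^2-2y^3$. Let $\mathcal Z$ be the Hilbert space of $\mathbb R^2$-valued functions

$$
\Phi(x,y)=\chi(y)\psi(x)+\Phi_0(x,y),\qquad \psi\in H^3_0(\omega),\quad\Phi_0\in H^2_0\big((0,1);H^2_0(\omega)\big),
$$

extended constantly in $y$ outside $[0,1]$. Define

$$
L_h\Phi=\operatorname{rot}\big[\Phi(x,z/h)\big]\in\mathcal V_h,\qquad\text{so that}\quad\tau L_h\Phi=-\operatorname{div}\psi .
$$

The chain rule and the embedding $H^2(\omega)\subset L^\infty\cap W^{1,4}$ give

$$
\|L_h\Phi\|_{H^1(Q)}\le C\|\Phi\|_{H^2_yH^2_x},\qquad
\|\partial_t(L_h\Phi)\|_{L^2_tL^2(Q)}\le C\|\Phi\|_{H^1_t\mathcal Z}.\tag{7}
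$$

The constants depend on $\min h$ and on the norm of $h$ in $L^\infty_tH^2\cap H^1_tH^1$.

Suppose these quantities are controlled along a sequence $h^n\to h$ in $L^4_tH^2$, and that $\Phi^n\to\Phi$ in $H^1_t\mathcal Z$. Then

$$
L_{h^n}\Phi^n\to L_h\Phi\quad\text{in }L^4_tH^1(Q)\cap C_tL^2(Q),\text{ and weakly in }H^1_tL^2(Q).\tag{8}
$$

For a fixed smooth $\Phi$ this follows from the chain rule. The general case follows from (7) by density.

**Lemma 5.** *Let $\gamma+\kappa>0$. A weak solution with $h>0$ on $[0,T]$ satisfies (6) for every $w=L_h\Phi$ with $\Phi\in H^1_t\mathcal Z$.*

*Proof.* Approximate $\Phi$ by smooth $\Phi^n$ with $\partial_y\Phi^n$ compactly supported in $[0,T]\times\omega\times(0,1)$. If $h^n$ is a sufficiently close smooth approximation of $h$, then $L_{h^n}\Phi^n$ is a test field. Pass to the limit using (8). For the convective term, use $u\in L^\infty_tL^2\cap L^2_tH^1(Q)\subset L^{8/3}_tL^4$. ∎

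## 3. The distance estimate

In this section $\gamma+\kappa>0$, and $(u,h)$ is a weak solution with $h>0$ on $[0,T]$. Set

$$
Y^2=\|Du\|^2+\|\nabla h_t\|^2+\kappa\|\Delta h_t\|^2\le C\big(1+(\gamma+\kappa)^{-1}\big)\mathcal D .
$$

Let $M$ bound $\gamma$, $\kappa$, $\|u_0\|_{h_0}$, $\operatorname{ess\,sup}(\|u\|_h+\|h\|_{H^2})$ and $\int_0^TY^2$.

In case (P), take $\zeta=1$, $\sigma=0$ and $r_0=1/4$. In case (C), take $\sigma=1$ and choose $r_0\le1/4$, depending only on $M$ and $\omega$, such that $h\ge1/2$ within distance $4r_0$ of $\partial\omega$. Then fix $\zeta\in C_c^\infty(\omega;[0,1])$ equal to $1$ at distance at least $r_0$ from $\partial\omega$. We may decrease $r_0$ freely. Put

$$
\xi=\zeta\nabla h,\qquad X=\|\Delta\xi\|,\qquad S=\int_\omega\frac{dx}h .
$$

The quantity $X$ is equivalent to $\|\xi\|_{H^2}$. Unless stated otherwise, constants in this section depend only on $\omega$, $M$, $r_0$ and $\zeta$. In particular, they do not depend on $T$ or $\min h$.

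**Proposition 6.** *Assume $h_0\in H^3_{\rm loc}$ if $\kappa>0$. Then, for all $t\le T$,*

$$
S(t)+\kappa X(t)^2+\int_0^tX^2\le C\Big(1+S(0)+\kappa X(0)^2+\sigma t+\int_0^t\big(\|f\|+\|g\|_{H^{-1}}^2\big)\Big).\tag{9}
$$

*The terms containing $\kappa$ are omitted if $\kappa=0$.*

We use an inequality of Lions–Villani type [13]. If $k\ge0$, $\ell\in\{2,4\}$ and $\nabla k\in W^{1,\ell}_0(\omega)$, then

$$
\big\||\nabla k|^2/k\big\|_\ell\le C\|\nabla^2k\|_\ell .\tag{10}
$$

To prove it, put $G=|\nabla k|^2/(k+\varepsilon)$ and integrate the divergence of $G^{\ell-1}\nabla k$. This gives $(\ell-1)\int G^\ell\le C\int G^{\ell-1}|\nabla^2k|$. Apply Hölder's inequality and let $\varepsilon\to0$.

In particular,

$$
\Theta:=|\nabla^2h|+\frac{|\nabla h|^2}h\qquad\text{satisfies}\qquad\|\Theta\|\le C.\tag{11}
$$

*Proof of Proposition 6.* Let $J$ be convolution in $x$ with an even mollifier of small width $\delta$. Set

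$$
\psi=\zeta J^2\xi,\qquad X_\delta=\|\Delta J\xi\|,\qquad\Psi=\psi\,\chi(z/h),\qquad w=\operatorname{rot}\Psi,\qquad b=-\operatorname{div}\psi .
$$

By Lemma 5, we may use $w$ in (6). Uniformly in $\delta$,

$$
\|\psi\|_{H^1}\le C,\qquad\|\psi\|_{H^2}\le CX_\delta,\qquad\|\psi_t\|+\|h_t\|_4\le CY .
$$

Define

$$
R_1=|\nabla\psi|+\frac{|\psi||\nabla h|+|\psi|^2}{h},\qquad
R_2=|\nabla^2\psi|+\frac{|\nabla\psi||\nabla h|+|\psi|\Theta}{h},\qquad A=1+\|R_1\| .
$$

In $\Omega_h$ we have $\Psi=3z^2\psi h^{-2}-2z^3\psi h^{-3}$. Therefore

$$
|\nabla^2\Psi|+h|\nabla^2\partial_z\Psi|\le CR_2,\qquad
|w|^2\le C\Big(\frac{R_1}h+R_1^2\Big),\qquad
h|\Psi_t|^2\le C\big(|\psi_t|^2+R_1h_t^2\big).\tag{12}
$$

Since also $|b|\le CR_1$, we have $\|w\|_h\le CA$.

**Step 1: the plate terms.** Put $G=\nabla(h+\kappa h_t)$, so that $\zeta G=\xi+\kappa\xi_t$. Then

$$
\int_\omega\Delta(h+\kappa h_t)\Delta b=\int_\omega G\cdot\Delta^2\psi
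=X_\delta^2+\frac\kappa2\frac d{dt}X_\delta^2+\int_\omega G\cdot[\Delta^2,\zeta]J^2\xi .
$$

The commutator has order three and vanishes in case (P). Moving one derivative onto $G$ bounds the last integral by $C\sigma(1+Y)X_\delta$. The terms of (6) containing $\gamma$ and $g$ are bounded by $C(Y+\|g\|_{H^{-1}})X_\delta$.

**Step 2: the viscous term.** Use $\partial_zu_3=-\operatorname{div}v$, and move all derivatives off $v$. No boundary terms appear, because $v\in H^1$ vanishes outside $\Omega_h$ and $\Psi$ extends across the plate as a polynomial in $z$. We obtain

$$
\int_{\Omega_h}Du:Dw=-\int_{\Omega_h}\Big(v\cdot\partial_z^3\Psi+v\cdot(\Delta+\nabla\operatorname{div})\partial_z\Psi+\nabla u_3\cdot\nabla\operatorname{div}\Psi\Big).
$$

Since $\partial_z^3\Psi=-12\psi/h^3$, (4) and (12) give

$$
\Big|\int_{\Omega_h}Du:Dw-12\int_\omega\frac{q\cdot\psi}{h^3}\Big|\le CY\|h^{1/2}R_2\| .
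$$

**Step 3: the inertial term.** Because $\chi'(1)=0$, we have $\Psi_t=\psi_t$ on the plate. The Gauss formula yields

$$
(u,w_t)_h=\int_{\Omega_h}(\nabla u_3-\partial_zv)\cdot\Psi_t+\int_\omega(h_t\nabla h+\nabla h_t)\cdot\psi_t .
$$

By (12), $\|\Psi_t\|^2\le C(\|\psi_t\|^2+\|R_1\|\|h_t\|_4^2)\le CAY^2$. Also $\|h_t\nabla h\|\le\|h_t\|_4\|\nabla h\|_4\le CY$. Hence

$$
|(u,w_t)_h|\le CAY^2 .
$$

**Step 4: the convective term.** By the Gauss formula,

$$
\int_{\Omega_h}(u\cdot D)w\cdot u=\int_\omega h_t^2b-\int_{\Omega_h}(u\cdot D)u\cdot w .
$$

The first integral on the right is bounded by $\|h_t\|_4^2\|b\|\le CY^2$.

For the second, put $U(x)=\|u(x,\cdot)\|_{L^2(0,H)}$. Then $\|U\|\le C$ and $\|U\|_{H^1}\le\|u\|_{H^1(Q)}\le CY$. Ladyzhenskaya's inequality on the two-dimensional set $\omega$ gives $\|U\|_4\le CY^{1/2}$. By (12), $|w|\le C(h^{-1}+R_1)$. Consequently

$$
\big\||u||w|\big\|\le C\big(\|u/h\|+\|U\|_4\|R_1\|_4\big)\le C\big(Y+Y^{1/2}\|R_1\|_4\big).
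$$

The convective term is therefore bounded by $C(Y^2+Y^{3/2}\|R_1\|_4)$.

Inserting Steps 1–4 in (6), we find for almost every $t$

$$
\begin{aligned}
\Big[\frac\kappa2X_\delta^2\Big]_0^t&+\int_0^t\Big(X_\delta^2+12\int_\omega\frac{q\cdot\psi}{h^3}\Big)
\le C\big(A(0)+A(t)\big)+C\int_0^tA\big(Y^2+\|f\|\big)\\
&+C\int_0^t\Big(Y\|h^{1/2}R_2\|+Y^{3/2}\|R_1\|_4+\big(Y+\sigma+\|g\|_{H^{-1}}\big)X_\delta\Big).
\end{aligned}\tag{13}
$$

**Step 5: removing the mollifier.** In this step, $C'$ may depend on $\min h$ but not on $\delta$. The Sobolev and Ladyzhenskaya inequalities give

$$
A\le C',\qquad\|R_1\|_4\le C'(1+X_\delta^{1/2}),\qquad\|R_2\|\le C'X_\delta,\qquad\Big|\int_\omega\frac{q\cdot\psi}{h^3}\Big|\le C'Y .
$$

By Young's inequality, (13) bounds $\kappa\sup_tX_\delta^2+\int_0^TX_\delta^2$ independently of $\delta$. Hence $\xi\in L^2_tH^2$, and $\xi\in L^\infty_tH^2$ if $\kappa>0$.

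As $\delta\to0$, it follows that $\psi\to\zeta^2\nabla h$ in $L^2_tH^2$, and boundedly in $H^1$ at each time. Thus $R_1$ converges in $L^4_tL^4$, $R_2$ converges in $L^2_tL^2$, and $A$ converges pointwise and boundedly. So (13) holds, with the same constant $C$, for $\psi=\zeta^2\nabla h$ and with $X$ in place of $X_\delta$. We use this $\psi$ from now on.

**Step 6: bounds independent of the gap.** Put $\Lambda=|\nabla\psi|+\zeta^2\Theta$. Since $|\nabla h|^2/h\le\Theta$, we have pointwise

$$
R_1\le C\Lambda,\qquad hR_2^2\le C\big(|\nabla^2\psi|^2+\Lambda^2\Theta\big).\tag{14}
$$

By (11), $\|\Lambda\|\le C$. To estimate $\|\Lambda\|_4$, apply (10) with $\ell=4$ to $k=\zeta^2h$. The identities

$$
\nabla k=\psi+h\nabla\zeta^2,\qquad\zeta\nabla\sqrt h=\nabla\sqrt k-\sqrt h\,\nabla\zeta,\qquad\zeta^2\nabla^2h=\nabla\psi-\nabla h\otimes\nabla\zeta^2
$$

then give

$$
\|\Lambda\|_4\le C(\|\nabla\psi\|_4+\sigma)\le C\big(\min\{X,X^{1/2}\}+\sigma\big).
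$$

Combining this with (11), (14) and $\int\Lambda^2\Theta\le\|\Lambda\|_4^2\|\Theta\|$, we get

$$
A\le C,\qquad\|R_1\|_4\le C(X^{1/2}+\sigma),\qquad\|h^{1/2}R_2\|\le C(X+\sigma).
$$

By Young's inequality, the right side of (13) is at most

$$
C+\frac12\int_0^tX^2+C\int_0^t\big(Y^2+\sigma+\|f\|+\|g\|_{H^{-1}}^2\big).
$$

Finally, $\operatorname{div}q=-h_t$ implies

$$
12\int_\omega\frac{\zeta^2q\cdot\nabla h}{h^3}=6\frac d{dt}\int_\omega\frac{\zeta^2}h+6\int_\omega\frac{q\cdot\nabla\zeta^2}{h^2}.
$$

Where $\zeta\ne1$ we have $h\ge1/2$. So the last integral is bounded by $C\sigma Y$, and $S\le\int\zeta^2/h+C$. This proves (9) for almost every $t$, and for every $t$ by lower semicontinuity. ∎

**Lemma 7.** *At every time, $\log_+(1/\min_x h)\le C(1+X)^2(1+S)^2$.*

*Proof.* Let $m=h(x_0)$ be the minimum. We may assume $m<r_0^2$ and $X<\infty$. Then $\zeta=1$ on the disc of radius $r_0$ about $x_0$, and $\xi(x_0)=0$.

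For $r=|x-x_0|\le r_0$, the Cauchy–Schwarz inequality in Fourier variables gives the Brezis–Wainger bound [3]:

$$
|\xi(x)|^2\le CX^2\int_{\mathbb R^2}\frac{\min\{1,r^2|\eta|^2\}}{(1+|\eta|^2)^2}\,d\eta\le CX^2r^2\log\frac1r .
$$

In case (P), the integral is replaced by a sum. Integrating along rays gives $h(x)\le m+CXr^2\sqrt{\log(1/r)}$. Hence

$$
C(1+X)S\ge\int_{\sqrt m}^{r_0}\frac{dr}{r\sqrt{\log(1/r)}}=\sqrt{2\log(1/m)}-2\sqrt{\log(1/r_0)} .
$$

This proves the lemma. ∎

**Proof of Theorem 1(a) and (c).** Apply Proposition 6 on any interval $[0,T']\subset[0,T]$ on which $h>0$. Since $\kappa>0$, it bounds both $S$ and $X$. Lemma 7 then gives $h\ge c>0$, with $c$ independent of $T'$. By continuity, there is no first contact time. As $r_0$ may be decreased, $h\in L^\infty_tH^3_{\rm loc}$.

For (c), the energy inequality makes $M$ independent of $T$. Thus $S+X^2\le C(1+\sigma t)$, and Lemma 7 gives $\log_+(1/\min_x h)\le C(1+\sigma t)^3$. ∎

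## 4. Compactness with or without contact

**Lemma 8.** *For every profile $h$, the closure of $\mathcal T_h$ in $\mathcal H_h$ contains $\mathcal V_h$. If $\min h>0$, this closure is $\mathcal H_h$.*

*Proof.* Write $u=\operatorname{rot}\Psi$ with $\Psi=\int_0^zv$.

Suppose first that $h$ has zeros and $u\in\mathcal V_h$. Let $d(x)$ be the distance to $\{h=0\}$. Choose a cutoff $\theta_\varepsilon(x)\in[0,1]$ equal to $0$ for $d\le\varepsilon$ and to $1$ for $d\ge2\varepsilon$, with $|\nabla\theta_\varepsilon|\le C/\varepsilon$. Then

$$
\operatorname{rot}(\theta_\varepsilon\Psi)=\theta_\varepsilon u-(\nabla\theta_\varepsilon\cdot\Psi)e_3 .
$$

By continuity on vertical lines, $u=0$ almost everywhere above $\{h=0\}$. Hence $\theta_\varepsilon u\to u$. Moreover, $h\le Cd^{3/4}$ by Sobolev embedding, and $|\Psi|\le h^{3/2}\|\partial_zv(x,\cdot)\|_{L^2}$. The second term is therefore $O(\varepsilon^{1/8})$ in $L^2(Q)$.

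In both cases of the lemma, we may now assume that $h\ge c>0$ on the horizontal support of $\Psi$. Replace $\Psi$ by $\Psi(x,(1+\varepsilon)z-\varepsilon c/2)$. Its $z$-derivative is then supported away from the floor and the plate. In case (C), split $\Psi$ by a partition of unity in $x$, and translate the pieces slightly into $\omega$. Finally, mollify. Each operation changes $\operatorname{rot}\Psi$ arbitrarily little in $L^2(Q)$, and the resulting field belongs to $\mathcal T_h$. ∎

**Lemma 9.** *Let $h^n(t)$ be profiles, bounded in $L^\infty_tH^2$ and converging uniformly to $h$. Let $u^n(t)\in\mathcal V_{h^n(t)}$, with $\operatorname{ess\,sup}\|u^n\|_{h^n}$ and $\int_0^T\|Du^n\|^2$ bounded. Suppose that, for almost every $t$, the sequence $(u^n(t),w)_{h^n(t)}$ converges for every $w\in\mathcal T_{h(t)}$. Then $u^n$ converges in $L^2((0,T)\times Q)$, and its limit lies in $\mathcal V_{h(t)}$ for almost every $t$.*

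*Proof.* Fix such a time, and consider a subsequence along which $\|Du^n(t)\|\le R$. By Rellich's theorem, along a further subsequence $v^n$ converges in $L^2$, and $u_3^n$ converges in $L^2(\{z<h-\varepsilon\})$ for each $\varepsilon>0$.

For large $n$ and $z>h-\varepsilon$, the value $u_3^n(x,z)$ differs from its vertical mean over $(h-2\varepsilon,h-\varepsilon)$ by at most $\sqrt{3\varepsilon}\,\|\partial_zu^n_3(x,\cdot)\|_{L^2}$. So the subsequence converges in $L^2(Q)$ to an element of $\mathcal V_{h(t)}$. By Lemma 8 and the hypothesis, this element does not depend on the subsequence.

Let $I_{n,k}$ be the set of times at which both $\|Du^n\|$ and $\|Du^k\|$ are at most $R$. We have shown that $\mathbf 1_{I_{n,k}}\|u^n-u^k\|_{L^2(Q)}\to0$ almost everywhere as $n,k\to\infty$. The complement of $I_{n,k}$ has measure at most $C/R^2$. By dominated convergence,

$$
\limsup_{n,k\to\infty}\int_0^T\|u^n-u^k\|_{L^2(Q)}^2\le C/R^2 .
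$$

Let $R\to\infty$. The last assertion holds because $\liminf_n\|Du^n(t)\|<\infty$ almost everywhere, by Fatou's lemma. ∎

In this situation we also have $\mathbf 1_{\Omega_{h^n}}Du^n\rightharpoonup\mathbf 1_{\Omega_h}Du$ in $L^2$, as one sees by testing away from the graph of $h$.

## 5. Global existence

We use a linear operator $\mathcal B$ on mean-zero functions such that $-\operatorname{div}\mathcal Bb=b$ and $\mathcal B:H^k_0\to H^{k+1}_0$ is bounded for $k=0,1,2$. In case (P), take $-\nabla\Delta^{-1}$. In case (C), take Bogovskiĭ's operator with its sign reversed [2].

### Proof of Theorem 1(b)

We use a moving Galerkin basis, as in [8]. We give the argument because we need both geometries and inequality (2).

**Approximation.** Choose increasing finite-dimensional spaces $W_n$ with dense union in the mean-zero subspace of $H^2_0$. Choose $\mathcal N_n$ likewise in $\{\Phi\in\mathcal Z:\operatorname{div}\Phi(\cdot,1)=0\}$. The spaces $\mathcal Z_n=\chi\,\mathcal BW_n\oplus\mathcal N_n$ have dense union in $\mathcal Z$.

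We seek $h^n(t)\in h_0+W_n$ and $u^n(t)\in L_{h^n(t)}\mathcal Z_n$ such that $h^n_t=\tau u^n$ and (6) holds for all $w=L_{h^n}\Phi$ with $\Phi\in\mathcal Z_n$. Take $h^n(0)=h_0$, and let $u^n(0)$ be the orthogonal projection of $u_0$ onto $L_{h_0}\mathcal Z_n$. Since $\mathcal T_{h_0}\subset L_{h_0}\mathcal Z$, Lemma 8 gives $u^n(0)\to u_0$.

While $h^n>0$, this is a Carathéodory system of ordinary differential equations with positive definite mass matrix. By the product rule, (6) extends to $\Phi\in H^1_t\mathcal Z_n$. Taking $w=u^n$ and using the transport formula gives (2) with equality. Thus energy and dissipation are bounded on bounded time intervals, independently of $n$. The solution continues as long as $h^n$ stays away from zero.

Fix $T$. Let $c$ be the constant given by Theorem 1(a) for these bounds. Let $T_n$ be the first time at which $\min_x h^n=c/2$, or $T$ if there is no such time in $[0,T]$. By equicontinuity, along a subsequence $T_n\to T_\infty>0$. We work on $[0,T']$ with $T'<T_\infty$, passing to subsequences as needed.

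**Convergence of the velocity.** We have $h^n\to h$ weakly in $H^1_tH^2$ and strongly in $C_tW^{1,4}$. For fixed $\Phi\in\bigcup_j\mathcal Z_j$, (6) and (7) bound $(u^n,L_{h^n}\Phi)_{h^n}$ in $W^{1,4/3}(0,T')$. We may therefore assume that these functions converge uniformly.

At each time, $L_{h^n}\Phi\to L_h\Phi$ in $L^2(Q)$, and $\mathcal T_h\subset L_h\mathcal Z$. By density, the hypothesis of Lemma 9 holds. Hence $u^n\to u$ strongly in $L^2$.

**Convergence of the curvature.** Let $P_n$ be the $H^2$-orthogonal projection onto $W_n$. Put

$$
b^n=h^n-h_0-P_n(h-h_0),\qquad w^n=L_{h^n}(\chi\,\mathcal Bb^n).
$$

Then $b^n(0)=0$, and $b^n\to0$ weakly in $H^1_tH^2$ and strongly in $C_tH^1$. By (7), $w^n\to0$ in $H^1(Q)$ uniformly in time, and weakly in $H^1_tL^2(Q)$. Testing with $w^n$ and using the strong convergence of $u^n$ gives

$$
\int_0^{T'}\!\!\int_\omega\Delta(h^n+\kappa h^n_t)\,\Delta b^n\to0 .
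$$

Since $h^n-b^n\to h$ strongly in $H^1_tH^2$, it follows that

$$
\int_0^{T'}\|\Delta b^n\|^2+\frac\kappa2\|\Delta b^n(T')\|^2\to0 .
$$

Thus $h^n\to h$ in $L^2_tH^2$, and by boundedness in $L^4_tH^2$.

**The limit.** By (8) and density, (6) holds in the limit for all $w=L_h\Phi$ with $\Phi\in H^1_t\mathcal Z$. Every test field $\operatorname{rot}\Psi$ has this form: take $\Phi(t,x,y)=\Psi(t,x,yh)$ and use $h\in H^1_tH^2$. The energies converge at almost every time, so the limit is a dissipative weak solution.

Theorem 1(a) gives $h\ge c$ on $[0,T_\infty)$. By equicontinuity, $\min_x h^n(T_n)>c/2$ for large $n$. Hence $T_n=T$. A diagonal argument with $T\to\infty$ completes the proof. ∎

### Proof of Theorem 3

By Lemma 8, choose $u_0^n\in\mathcal T_{h_0}$ converging to $u_0$. Choose smooth positive profiles $h_0^n\to h_0$ in $H^2$, so close to $h_0$ that $u_0^n\in\mathcal T_{h_0^n}$. Put $\kappa_n=\kappa+\varepsilon_n$, where $\varepsilon_n\downarrow0$ and $\varepsilon_n\|h_0^n\|_{H^3}^2\le1$.

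Let $(u^n,h^n)$ be the corresponding solutions from Theorem 1(b). By (2), their energies and integrated dissipations are uniformly bounded on bounded intervals. Along a subsequence, $h^n\to h\ge0$ locally uniformly.

Choose a countable family of functions $\varphi\in C_c^\infty(\omega\times(0,\infty);\mathbb R^2)$ that approximates each such function in $C^1$, with supports in arbitrarily small neighbourhoods of its support. Let $w=\operatorname{rot}\int_0^z\varphi$ for a member of this family. Let $I$ be a compact interval with rational endpoints on which $w\in\mathcal T_{h(t)}$.

For large $n$, we also have $w\in\mathcal T_{h^n(t)}$ on $I$. Then (6) bounds $(u^n,w)_{h^n}$ in $H^1(I)$. A diagonal argument gives the hypothesis of Lemma 9, so $u^n\to u$ strongly in $L^2$ on bounded time intervals.

Every test field for $h$ is a test field for $h^n$ when $n$ is large. We can therefore pass to the limit in (6). Lower semicontinuity gives (2) with $s=0$.

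Now let $\kappa=0<\gamma$. Then $M$, $S(0)$ and $\kappa_nX(0)^2$ are bounded independently of $n$. Proposition 6 and Lemma 7 give

$$
\sup_{t\le T}S_n+\int_0^T\Big(X_n^2+\log_+\frac1{\min_x h^n}\Big)\le C_T .
$$

Fatou's lemma and weak lower semicontinuity give the stated estimate. ∎

## 6. Proof of Theorem 4

**Part (b).** We adapt the multiplier that Chueshov and Ryzhkova [9] used in the linear problem. Suppose $h\ge m>0$ for $t\ge t_0$. Put $b=h-h_*$. Since $b$ has mean zero, minimality of $h_*$ gives $\int\Delta h_*\Delta b=0$. Thus

$$
\mathcal E:=E-\tfrac12\|\Delta h_*\|^2=\tfrac12\big(\|u\|_h^2+\|\Delta b\|^2\big).
$$

Choose a smooth $\theta(z)$ equal to $0$ for $z\le m/4$ and to $1$ for $z\ge m/2$. Set

$$
w=\operatorname{rot}(\theta\,\mathcal Bb)=(\theta'\mathcal Bb,\ \theta b).
$$

Then $\|w\|_{W^{1,4}(Q)}\le C\|\Delta b\|$ and $\|w_t\|_h\le C\|h_t\|$. Integration along vertical lines, and Sobolev's inequality for $v$, give

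$$
\|u\|_h+\|v\|_4\le C\|Du\| .
$$

Each summand of $(u\cdot D)w\cdot u$ either contains a factor $v$ or equals $u_3^2\theta'b$. Since $\|u\|$ is bounded, the convective term in (6) is bounded by $C\mathcal D^{1/2}\|\Delta b\|$. The same holds for the viscous and damping terms. Also $|(u,w_t)_h|\le C\mathcal D$ and $|(u,w)_h|\le C\mathcal E$.

These bounds justify using $w$ in (6) after time $t_0$, by approximating $\mathcal Bb$ in $L^2_tH^3_0\cap H^1_tH^1_0$. For almost all $t>s>t_0$, we obtain

$$
\int_s^t\mathcal E\le C\Big(\mathcal E(s)+\mathcal E(t)+\int_s^t\mathcal D\Big)\le C\mathcal E(s),
$$

where the last step uses (2). Hence $F(s)=\int_s^\infty\mathcal E$ satisfies $F\le-CF'$ and decays exponentially. By (2), $\mathcal E(t)\le F(t-1)$ for almost every $t>t_0+1$. This proves (3).

The constants depend only on $\omega$, $m$, $t_0$ and upper bounds for $E(0)$, the volume, $\gamma$ and $\kappa$.

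**Part (a).** For $\kappa>0$, combine Theorem 1(c) with part (b).

For $\kappa=0<\gamma$, we have $\sigma=0$, and $M$ is independent of $T$ and $n$. So (9) bounds $\int_0^\infty\|\nabla\Delta h^n\|^2$ uniformly. By interpolation, $h^n\to h$ in $L^2_tH^2$ on bounded intervals. Along a subsequence the energies converge almost everywhere, so the limit is dissipative.

The function $t\mapsto\|h(t)-h_*\|_\infty$ is uniformly continuous. It is bounded by $C\|\nabla\Delta h\|$, so it is square integrable on $(0,\infty)$. It therefore tends to zero. Since $h_*$ is a positive constant, part (b) applies.

**Part (c).** For large $n$, the approximations in Theorem 3 have a common positive lower bound on $[0,\infty)$. Otherwise, a subsequence $h^n(t_n)$ would converge weakly in $H^2$ and uniformly to a profile that touches the floor. This profile would have volume $\int h_0$ and bending energy at most $E(0)$, contrary to the hypothesis.

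Part (b) thus holds for the approximations with uniform constants. Estimate (3) passes to the limit by lower semicontinuity. ∎

## 7. Proof of Theorem 2

The example rests on the identity $(1+\kappa\partial_t)e^{-t/\kappa}=0$, which lets a Kelvin–Voigt plate retain a rough tip. For rigid bodies, collisions caused by roughness were found by Gérard-Varet and Hillairet [10].

Choose $\beta\in(1,2)$ with $\beta+1>s$. Choose $\alpha>0$ with $1/\alpha\in\mathbb N$ and $\beta(1+4\alpha)<2$. Work in a disc inside $\omega$, centred at the origin, and write $r=|x|$. Take radial, mean-zero functions $\theta$ and $\phi$, compactly supported in this disc, such that:

- $\theta$ is smooth, $\theta\le1$, and $\theta=1$ near $0$;
- $\phi$ is smooth away from $0$, $|\phi|\le1/2$, and $\phi=\varepsilon r^\beta$ on $\operatorname{supp}\theta$ for some $\varepsilon>0$.

For $0\le t\le1$, set

$$
m(t)=(1-t)^{1/\alpha},\qquad h=1-(1-m)\theta+e^{-t/\kappa}\phi .
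$$

Then $h_0=1+\phi\in H^s$, and $h>0$ except at $(t,x)=(1,0)$, where $h=0$. The function $h+\kappa h_t$ is smooth.

Let $q$ be the compactly supported radial field with $\operatorname{div}q=-h_t$. Put $\Psi=q\,\chi(z/h)$ and $u=\operatorname{rot}\Psi$. Let $p(t,x)$ be the compactly supported radial function with $\nabla p=-12q/h^3$. Then $\nabla p=\partial_z^2v$ in $\Omega_h$. The kinematic conditions hold, and we define $f$ and $g$ by (1). It remains to estimate these quantities near $x=0$, uniformly for $t<1$.

There, with $a=\varepsilon e^{-t/\kappa}$,

$$
h=m+ar^\beta,\qquad q=-x\Big(\frac{\dot m}2+\frac{\dot a\,r^\beta}{\beta+2}\Big).
$$

We have $r^\beta\le Ch$, $|\dot m|\le Ch^{1-\alpha}$ and $|\ddot m|\le Ch^{1-2\alpha}$. Leibniz's rule gives, in $\Omega_h$,

$$
|\partial_z^l\nabla^j\Psi|\le
\begin{cases}
Ch^{1-\alpha-l}\,r^{1-j},&j=0,1,\\
Ch^{-\alpha-l}\,r^{\beta+1-j},&j=2,3.
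\end{cases}
$$

A time derivative costs at most a further factor $h^{-\alpha}$. Consequently

$$
|u|+|Du_3|\le Ch^{-\alpha},\qquad|u_t|\le Ch^{-2\alpha},\qquad|Du|\le Ch^{-1-\alpha}.
$$

The pressure cancels the most singular viscous term, $\partial_z^2v$. The remaining terms give $|f|\le C(h^{-1-2\alpha}+h^{-\alpha}r^{\beta-2})$. Hence

$$
\int_0^h\big(|f|^2+|Du|^2\big)\,dz\le C\big(r^{-\beta(1+4\alpha)}+r^{2\beta-4}\big),
$$

which is integrable in $x$. Thus $f\in L^\infty_tL^2$, and $E$ and $\mathcal D$ are bounded.

Next, $|\nabla p|\le Cr^{1-\beta(2+\alpha)}$, so $|p|\le Cr^{2-\beta(2+\alpha)}$. This exponent exceeds $-2$, so $p$ is bounded in $L^\ell$ for some $\ell\in(1,2)$. The other terms in

$$
g=h_{tt}+\Delta^2(h+\kappa h_t)-\gamma\Delta h_t-p+\mathbf n\cdot Du_3|_{z=h}
$$

are bounded in $L^2$. Since $L^\ell\subset H^{-1}$ in two dimensions, $g\in L^\infty_tH^{-1}$.

For $t<1$, we have $h\in C^1$, $p\in C^1$ and $u\in H^2(\Omega_h)$, so integration by parts gives (6). Therefore $(u,h)$ is a weak solution on $[0,1]$, and it touches the floor at $t=1$. ∎
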